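\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}

\title{Green currents of rational maps, arithmetic intersection theory and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Green current of bidegree $(p,p)$ for every dominant rational self-map of a projective manifold, defined over a number field, whose dynamical degrees satisfy $d_{p-1}<d_p$ and $d_{p-1}d_{p+1}<d_p^2$. No algebraic stability and no condition on the indeterminacy set is required. We then show that the unramified preimages of every complex subvariety of codimension $p$, divided by $d_p^n$, converge to a multiple of this current. The main tool is a determinant inequality deduced from the arithmetic Hodge index theorem. For maps with transcendental coefficients, the Green current exists for almost every parameter, and we give examples where it does not exist.
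\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\subset\P^N$ be a connected projective manifold of dimension $k$, with the Fubini-Study form $\omega$, and let $f$ be a dominant rational self-map of $X$. Its {\it dynamical degrees} are
$$d_q:=\lim_{n\to\infty}\lambda_q(n)^{1/n},\qquad
\lambda_q(n):=\int_X (f^n)^*(\omega^q)\wedge\omega^{k-q}.$$
The sequence $d_0=1,d_1,\ldots,d_k$ is log-concave, and we set $d_{k+1}:=0$. Two basic problems in complex dynamics are to decide whether $d_p^{-n}(f^n)^*(\omega^p)$ has a limit, called the {\it Green current}, and whether this limit describes the preimages of subvarieties of codimension $p$.

For $p=1$, Sibony constructed the Green current of algebraically stable maps of $\P^k$ \cite{Sibony}. For $p=k$ and $d_{k-1}<d_k$, both problems are well understood \cite{Guedj,DNT}. For $1<p<k$, Dinh and Sibony used their super-potentials to construct the Green current of a map of $\P^k$ with $d_{p-1}<d_p$ under two assumptions: the map is algebraically $p$-stable, and the union of its infinite fibers has dimension at most $k-p$ \cite{DS}. Other results concern regular polynomial automorphisms \cite{Sibony,DS}, automorphisms of compact K\"ahler manifolds \cite{DSaut}, and compositions of a map with a generic linear map \cite{DV,Vigny}. However, a rational map may have no stable model \cite{Favre03}, and it usually contracts hypersurfaces. Some unstable toric maps of surfaces were treated by Diller and Roeder \cite{DR}. For a general map of $\P^k$ with $d_{p-1}<d_p$, Russakovskii and Shiffman proved that the preimages of a linear subspace are asymptotic to $(f^n)^*(\omega^p)$ when the subspace is outside a pluripolar set \cite{RS}. Their method neither produces a limit nor identifies the exceptional subspaces.

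In this article, we solve both problems for maps with algebraic coefficients, in every bidegree where
\begin{equation}\label{gap}
d_{p-1}<d_p\qquad\mbox{and}\qquad d_{p-1}d_{p+1}<d_p^2.
\end{equation}
Every map with $d_1>1$ has such a bidegree: take the first $p$ for which $d_p$ is maximal. Condition (\ref{gap}) means that $\nu<\mu$, where
$$\mu:=d_p/d_{p-1}\qquad\mbox{and}\qquad \nu:=\max(1,d_{p+1}/d_p).$$

Let $Z$ denote the union of the indeterminacy set and the critical set of $f$. We say that a positive closed $(p,p)$-current $T$ is {\it invariant} if it has no mass on $Z$ and $f^*(T)=d_pT$ on $X\setminus Z$.

\begin{theorem}\label{th_green}
Assume that $X\subset\P^N$ and $f$ are defined over a number field and that (\ref{gap}) holds. Then there is a non-zero positive closed $(p,p)$-current $T$ such that, for every $\delta>\sqrt{\nu/\mu}$ and every smooth test form $\Phi$,
$$\big|\big\langle d_p^{-n}(f^n)^*(\omega^p)-T,\Phi\big\rangle\big|\leq C_\delta\,\delta^n\|\Phi\|_{C^2}.$$
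The current $T$ is invariant and has no mass on pluripolar sets.
\end{theorem}

Let $H$ be an analytic subset of pure codimension $p$ in $X$. Its {\it unramified preimage} $H_n$ is the closure of
$$\big\{x:\ x,f(x),\ldots,f^{n-1}(x)\notin Z \ \mbox{ and }\ f^n(x)\in H\big\}.$$
For a very general linear section $H$, the current of integration $[H_n]$ is the usual pull-back of $[H]$. In the next result $H$ is arbitrary. In particular, it need not be defined over a number field.

\begin{theorem}\label{th_equi}
Let $f$ and $T$ be as in Theorem \ref{th_green}. For every analytic set $H\subset X$ of pure codimension $p$, there is a number $c(H)\geq0$ such that
$$d_p^{-n}[H_n]\longrightarrow c(H)\,T.$$
If $H$ is defined over a number field, the speed is the same as in Theorem \ref{th_green}. Moreover, for every $\epsilon>0$, we have $c(X\cap P)\geq1-\epsilon$ for all $P$ in a Zariski dense open set of projective subspaces of codimension $p$ in $\P^N$.
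\end{theorem}

So the normalized currents $[H_n]/\deg H_n$ converge to $T/\|T\|$ on a Zariski dense open set of linear sections. For these maps, the exceptional set of Russakovskii and Shiffman is contained in a countable union of proper algebraic sets. The theorem also shows that $T$ is independent of the embedding of $X$, up to a positive factor.

Any rational map over $\C$ is a very general member of a family defined over a number field: it is enough to view its transcendental coefficients as parameters. The next two results show that the arithmetic hypothesis can almost always, but not always, be removed.

\begin{theorem}\label{th_family}
Let $\pi:Y\to V$ be a surjective morphism with connected fibers between projective manifolds, and let $\widehat f$ be a dominant rational self-map of $Y$ with $\pi\circ\widehat f=\pi$, all defined over a number field. Assume that the restriction $f_t$ of $\widehat f$ to a very general fiber satisfies (\ref{gap}). Then, for Lebesgue almost every $t\in V$, the currents $d_p^{-n}(f_t^n)^*(\omega^p)$ converge to a non-zero invariant current.
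\end{theorem}

\begin{theorem}\label{th_example}
For $(a,b)$ in a residual subset of the torus $|a|=|b|=1$, the self-map
$$f([x:y:z],w):=\Big(\big[ax(y+z-x):by(z+x-y):z(x+y-z)\big],\ \frac{x}{y}\,w^2\Big)$$
of $\P^2\times\P^1$ has dynamical degrees $(d_1,d_2,d_3)=(2,4,2)$, and $4^{-n}(f^n)^*(\omega^2)$ does not converge.
\end{theorem}

\begin{remark}\rm
Neither inequality in (\ref{gap}) can be dropped from Theorem \ref{th_green}. For the first one, consider $z\mapsto1-z$ on $\P^1$. For the second one, consider the monomial map $(x^2/y,xy^2)$, for which $d_1^2=d_2=5$ and the masses $d_1^{-n}\lambda_1(n)$ oscillate, see \cite{Favre03}. Under the first inequality alone we still obtain an invariant current (Proposition \ref{prop_nogap}). Note that the second inequality excludes holomorphic endomorphisms of $\P^k$ when $p<k$.
\end{remark}

Here is the idea of the proofs. A model of $X$ over the integers has dimension $k+1$, and the integral
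$$\int\varphi_0\,\ddc\varphi_1\wedge\ldots\wedge\ddc\varphi_{k-p}\wedge(f^n)^*(\omega^p)$$
is an intersection number of $k+1$ arithmetic divisors. Of these, $k+1-p$ are fixed and $p$ move with $n$. The Hodge index theorem forces the pairing between the fixed group and the moving group to have rank one, up to an error which is exponentially small under (\ref{gap}). Hence all currents obtained from $p$ moving divisors are asymptotically proportional. We then show that $[H_n]$ is almost such a current, whatever its position with respect to the indeterminacy sets.

Several ingredients have earlier sources. The gap $d_1^2>d_2$ was exploited at the level of cohomology by Boucksom-Favre-Jonsson and Dang-Favre \cite{BFJ,DF}, and mixed degrees of all orders were used by Xie \cite{Xie}. Hodge index inequalities have recently been applied to the growth of degrees and of heights by Hu and Hu-Song \cite{Hu,HS}. We claim no novelty for the estimates on $\lambda_p(n)$ obtained on the way. Recovering a measure by varying a metric goes back to Szpiro-Ullmo-Zhang \cite{SUZ}. Jonsson and Reschke used heights to control the indeterminacy of birational maps of surfaces \cite{JR}, see also \cite{Li}. Our use of a regularization whose cost is only logarithmic in the scale follows \cite{DS}. The maps of $\P^2$ in Theorem \ref{th_example} are of the kind studied by Favre, Buff and Diller-Guedj \cite{Favre98,Buff,DG}.

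Paragraph \ref{s_div} contains the calculus on arithmetic divisors. Green currents are constructed in Paragraph \ref{s_green}, and preimages of subvarieties are studied in Paragraph \ref{s_equi}. Paragraph \ref{s_trans} deals with transcendental coefficients.

\medskip\noindent
{\bf Other notation.} We normalize $\ddc=\frac i\pi\partial\overline\partial$ and write $d:=d_p$. The mass of a positive $(p,p)$-current $S$ is $\|S\|:=\langle S,\omega^{k-p}\rangle$, and $\|H\|:=\deg H$. The symbol $\lesssim$ denotes an inequality up to a multiplicative constant. We write $a_n\lessapprox b_n$ if $a_n\leq C_\gamma e^{\gamma n}b_n$ for every $\gamma>0$. We fix a smooth convex function $\chi$ equal to $\max(x,0)$ for $|x|\geq1$, and a smooth function $0\leq\rho\leq1$ equal to $1$ for $x\leq0$ and to $0$ for $x\geq1$.

\section{Arithmetic divisors}\label{s_div}

In this paragraph, we recall the facts from arithmetic intersection theory that we need, and we prove the determinant inequality. We refer to \cite{BGS} for background.

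\subsection{Intersection numbers and positivity}

Let $K\subset\C$ be a number field containing $\sqrt{-1}$ over which $X$ and $f$ are defined, and let $O_K$ be its ring of integers. An {\it arithmetic variety} is a flat projective $O_K$-scheme with smooth and geometrically connected generic fiber. Its set of complex points has one component for each embedding of $K$. The one given by the inclusion $K\subset\C$ is the {\it principal component}. A {\it model} of $X$ is an arithmetic variety with a birational morphism onto the closure of $X$ in $\P^N_{O_K}$. Any two models are dominated by a third one.

An {\it arithmetic divisor} is a pair $D=(\Dc,g)$. Here $\Dc$ is a Cartier divisor, and the {\it Green function} $g$ is a function on the complex points, invariant under conjugation, such that $g+\log|h|$ is smooth for each local equation $h$ of $\Dc$. Its {\it curvature} is the smooth form $c_1(D):=\ddc g+[\Dc]$. It is {\it effective} if $\Dc$ is effective and $g\geq0$. We identify a divisor on a model with its pull-backs to higher models. Then $f^*D$ is well defined.

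For an integral closed subscheme $Y$ of dimension $j$, the intersection number $D_1\cdots D_j\cdot Y$ is symmetric and multilinear. It depends only on the associated Hermitian line bundles and satisfies the projection formula. We divide it by $[K:\Q]$, so that it does not change when $K$ is enlarged. We omit $Y$ when it is the whole variety, and we identify a subvariety of the generic fiber with its closure. If $Y$ is not contained in the support of $\Dc_1$, then
\begin{equation}\label{induction}
D_1\cdots D_j\cdot Y=D_2\cdots D_j\cdot(\Dc_1\cap Y)+\frac1{[K:\Q]}\int_{Y(\C)}g_1\,c_1(D_2)\wedge\ldots\wedge c_1(D_j).
\end{equation}

A divisor $D$ is {\it nef} if $c_1(D)\geq0$ and $D\cdot Y\geq0$ for every $Y$ of dimension $1$. Pull-backs of nef divisors are nef. If $D_1,\ldots,D_j$ are nef, then $D_1\cdots D_j\cdot Y\geq0$ for every $Y$ of dimension $j$ \cite{Zhang,Moriwaki}.

On the models of $X$, we write $D\preceq D'$ if $(D'-D)\cdot N_1\cdots N_k\geq0$ for all nef divisors $N_i$. This holds when $D'-D$ is effective or nef. Products of nef divisors are monotone for $\preceq$.

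\begin{definition}\rm
Let $B$ be nef. A divisor is {\it controlled by $B$}, with constant $C$, if it is the difference of two nef divisors which are $\preceq CB$. When we do not mention the constant, it is independent of the parameters $n$ and $G$ used below.
\end{definition}

For example, an effective divisor $D$ such that $CB-D$ is nef is controlled by $B$. We will use the following divisors.

\smallskip
(a) The divisor $F:=(0,1)$ is nef, and $F\cdot D_1\cdots D_k$ is the usual intersection number on the generic fiber. A product containing $F$ twice vanishes. An arithmetic divisor coming from ${\rm Spec}\,O_K$, of normalized degree $h$, has the same intersection numbers as $hF$.

(b) A hyperplane with its Fubini-Study Green function is nef. Let $L$ be the sum of this divisor and $F$, and let $L_n:=(f^n)^*L$. Then $L_n-F$ is nef and $c_1(L_n)=(f^n)^*\omega$.

(c) For a smooth real function $\varphi$ on the principal component of a model, let $[\varphi]:=(0,g)$, where $g$ is given by $\varphi$ on that component and on its conjugate, and vanishes elsewhere. Then
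\begin{equation}\label{test}
[\varphi]\cdot D_1\cdots D_k=\frac2{[K:\Q]}\int\varphi\,c_1(D_1)\wedge\ldots\wedge c_1(D_k),
\end{equation}
the integral being taken on the principal component. If $|\varphi|\leq C$ and $\ddc\varphi\geq-C\omega$ for an integer $C$, then $CL+[\varphi]$ is nef and $\preceq2CL$. So $[\varphi]$ is controlled by $L$.

(d) Let $\zeta_1,\ldots,\zeta_r$ be homogeneous polynomials of the same degree $\ell$, with coefficients in $O_K$, whose common zero set in $X$ is $Z$. Denote by $\|\cdot\|$ the pointwise Fubini-Study norm and set
$$v:=c-\tfrac12\log\textstyle\sum\|\zeta_j\|^2,$$
with $c>0$ so large that $v\geq1$ on all components. This is a Green function for the exceptional divisor of the blow-up of the ideal $(\zeta_1,\ldots,\zeta_r)$. Let $E$ be the resulting effective arithmetic divisor. The line bundle of $\ell(L-F)+cF-E$ is the pull-back of the Fubini-Study bundle by $[\zeta_1:\cdots:\zeta_r]$. So $CL-E$ is nef for $C$ large.

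\smallskip
The next lemma is a standard form of the arithmetic B\'ezout inequality.

\begin{lemma}\label{lem_bezout}
On an arithmetic variety, let $N$ be nef and let $D_\alpha$ be effective divisors such that $N-D_\alpha$ is nef. Let $Y$ be a union of irreducible components, of codimension $c$, of the intersection of their supports in the generic fiber. Then $P\cdot Y\leq P\cdot N^c$ for every product $P$ of the appropriate number of nef divisors.
\end{lemma}
\begin{proof}
We construct effective horizontal cycles $Y_j$ of codimension $j$, with support containing $Y$, such that $P\cdot N^{c-j}\cdot Y_j\leq P\cdot N^c$. Let $Y_0$ be the whole variety. For $j<c$, remove from $Y_j$ the components which contain no component of $Y$. For each remaining component $W$, some $\Dc_\alpha$ does not contain $W$. Replace $W$ by the horizontal part of $\Dc_\alpha\cap W$. This gives $Y_{j+1}$, and the inequality follows from (\ref{induction}).
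\end{proof}

\subsection{Positive part of a divisor}

Let $D=(\Dc,g)$. After blowing up the fractional ideal $\Oc+\Oc(-\Dc)$ and resolving the generic fiber, we can write $\Dc=\Dc^+-\Dc^-$, where $\Dc^\pm$ are effective Cartier divisors with disjoint supports. Then
$$D^+:=(\Dc^+,\chi(g))\qquad\mbox{and}\qquad D^-:=D^+-D=(\Dc^-,\chi(g)-g)$$
are effective arithmetic divisors.

\begin{lemma}\label{lem_plus}
Let $B\succeq F$ be nef, and let $D_1,D_2$ be effective divisors controlled by $B$. Then $(D_1-D_2)^+$ is controlled by $B$.
\end{lemma}
\begin{proof}
Write $D:=D_1-D_2=N-N'$ with $N,N'$ nef and $\preceq CB$. The divisor $M:=N'+D^+=N+D^-$ has curvature
$$\chi'(g)\,c_1(N)+(1-\chi'(g))\,c_1(N')+\chi''(g)\,dg\wedge d^cg\geq0.$$
An integral subscheme of dimension $1$ cannot lie in both $\Dc^+$ and $\Dc^-$. So one of the two expressions for $M$ shows that $M$ has non-negative degree on it. Hence $M$ is nef. Since $D_1+F-D^+$ is effective, we have $M\preceq N'+D_1+F\preceq C'B$. Finally, $D^+=M-N'$.
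\end{proof}

\subsection{A determinant inequality}

The following estimate is the main tool of the paper.

\begin{proposition}\label{prop_det}
Let $A,B$ be nef, let $M_j:=A^{k+1-j}\cdot B^j$, and let $1\leq q\leq k$. Let $P,P'$ be products of $k+1-q$ divisors controlled by $A$, and let $Q,Q'$ be products of $q$ divisors controlled by $B$. Then
$$\big|(P\cdot Q)(P'\cdot Q')-(P\cdot Q')(P'\cdot Q)\big|\leq C\,M_q\sqrt{M_{q-1}M_{q+1}},$$
where $C$ depends only on $k$ and on the constants of control.
\end{proposition}

We use the arithmetic Hodge index theorem in the form given by Yuan and Zhang \cite[Theorem 1.3]{YZ}: {\it if $N_1,\ldots,N_{k-1}$ are nef, and big on the generic fiber, and if $F\cdot D\cdot N_1\cdots N_{k-1}=0$, then $D^2\cdot N_1\cdots N_{k-1}\leq0$.} It implies the following version of Ptolemy's inequality, whose analogue for mixed areas appears in \cite{AS}.

\begin{lemma}\label{lem_ptolemy}
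Let $N_1,\ldots,N_{k-1}$ be nef and write $(ab):=a\cdot b\cdot N_1\cdots N_{k-1}$. For nef divisors $a,a',b,b'$, we have
$$\Big|\sqrt{(ab)(a'b')}-\sqrt{(ab')(a'b)}\Big|\leq\sqrt{(aa')(bb')}.$$
\end{lemma}
\begin{proof}
Adding a small rational multiple of $L$, we can assume that the $N_i$ are big on the generic fiber. By the Hodge index theorem, the pairing is not positive definite on any plane spanned by two divisors. Hence $(DD')^2\geq(DD)(D'D')$ for $D,D'$ nef. Take $D=a+xb$ and $D'=a'+yb'$ with $x,y$ positive rationals. We get
$$2\sqrt{(ab)(a'b')}\leq\frac{(aa')}{\sqrt{xy}}+\sqrt{xy}\,(bb')+\sqrt{y/x}\,(ab')+\sqrt{x/y}\,(a'b).$$
Minimizing in $xy$ and in $x/y$ gives one of the two inequalities. Exchanging $b$ and $b'$ gives the other one.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop_det}.}
The determinant is linear in each factor of $P,P',Q,Q'$, and a nef divisor $N$ equals $(N+A)-A$. So we can assume that the factors $N$ of $P,P'$ are nef with $A\preceq N\preceq CA$, and similarly for $Q,Q'$ and $B$. We can also assume that $M_q>0$, since otherwise all four products vanish.

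Let $P_i$ be obtained from $P$ by replacing its first $i$ factors by those of $P'$, and define $Q_j$ in the same way. All the numbers $m_{i,j}:=P_i\cdot Q_j$ are comparable to $M_q$. The four products with indices in $\{i-1,i\}\times\{j-1,j\}$ have $k-1$ factors in common. Apply Lemma \ref{lem_ptolemy} to the remaining factors. Since $(aa')\lesssim M_{q-1}$ and $(bb')\lesssim M_{q+1}$, we obtain
$$\Big|\log\frac{m_{i-1,j-1}\,m_{i,j}}{m_{i-1,j}\,m_{i,j-1}}\Big|\lesssim\frac{\sqrt{M_{q-1}M_{q+1}}}{M_q}.$$
Summing over $i,j$ gives the same bound for the logarithm of the quotient of $(P\cdot Q)(P'\cdot Q')$ by $(P\cdot Q')(P'\cdot Q)$. Both numbers are $\lesssim M_q^2$, and the result follows. \hfill$\square$

\section{Green currents}\label{s_green}

In this paragraph, we estimate the intersection numbers of the divisors $L_n$ and we prove Theorem \ref{th_green}.

\subsection{Growth of mixed degrees}

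We have $\lambda_q(n)=F\cdot L^{k-q}\cdot L_n^q$. Define $\widehat\lambda_q(n):=L^{k+1-q}\cdot L_n^q$ and $\lambda_{k+1}:=0$. The growth rate of $\widehat\lambda_q$ was computed by Song \cite{Song}. We give a direct proof of the bounds we need.

\begin{lemma}\label{lem_split}
Let $P$ and $Q$ be products of $k+1-q$ and of $q$ nef divisors respectively, with $1\leq q\leq k+1$. Then
$$P\cdot(f^m)^*Q\leq2^k\big[(P\cdot L_m^q)(F\cdot L^{k-q}\cdot Q)+(F\cdot P\cdot L_m^{q-1})(L^{k+1-q}\cdot Q)\big],$$
where the first term is omitted if $q=k+1$.
\end{lemma}
\begin{proof}
Take the product over $O_K$ of a model carrying $P$ and $L_m$ with a model carrying $Q$. The left hand side equals ${\rm pr}_1^*P\cdot{\rm pr}_2^*Q\cdot\Gamma$, where $\Gamma$ is the graph of $f^m$. This graph is a component, of codimension $k$, of the set of points $(x,y)$ such that $f^m(x)$ and $y$ have the same image in $\P^N$. The diagonal of $\P^N\times\P^N$ is cut out by the integral sections $x_iy_j-x_jy_i$, whose norms are at most $1$. So Lemma \ref{lem_bezout} allows us to replace $\Gamma$ by $({\rm pr}_1^*L_m+{\rm pr}_2^*L)^k$. Expand this power. By the projection formula, a term vanishes unless one model carries $k+1$ divisors and the other carries $k$. In that case, it is the arithmetic intersection number on the former times the geometric one on the latter.
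\end{proof}

Since $F\preceq L$ and $F\preceq L_m$, we deduce that
\begin{align}
P\cdot(f^m)^*Q&\leq2^{k+1}(P\cdot L_m^q)(L^{k+1-q}\cdot Q),\label{split1}\\
P\cdot(f^m)^*Q&\leq2^{k}(P\cdot L_m^q)(F\cdot L^{k-q}\cdot Q)\quad\mbox{if $F$ is a factor of $P$},\label{split2}\\
\widehat\lambda_q(m+n)&\leq2^k\big[\widehat\lambda_q(m)\lambda_q(n)+\lambda_{q-1}(m)\widehat\lambda_q(n)\big].\label{split3}
\end{align}
The first two inequalities show that $\widehat\lambda_q$ and $\lambda_q$ are sub-multiplicative up to a constant. So $\widehat\lambda_q(n)^{1/n}$ has a finite limit, and $\lambda_q(n)\gtrsim d_q^n$. Taking $m=n$ in (\ref{split3}), we see that this limit is at most $\max(d_{q-1},d_q)$.

For $n\geq1$ and a real number $G\geq1$, we now fix
$$A:=L+L_1,\qquad B_{n,G}:=L+L_1+\cdots+L_n+GF,\qquad M_q:=A^{k+1-q}\cdot B_{n,G}^q.$$

\begin{lemma}\label{lem_M}
Assume (\ref{gap}). Then, uniformly in $G$,
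\begin{align*}
M_{p-1}&\lessapprox d^n\mu^{-n}(1+G\mu^{-n}), & M_p&\lessapprox d^n(1+G\mu^{-n}),\\
M_{p+1}&\lessapprox d^n(\nu^n+G), & M_{p+2}&\lessapprox d^n\nu^n(\nu^n+G)\quad(p<k).
\end{align*}
\end{lemma}
\begin{proof}
Let $0=n_0\leq n_1\leq\cdots\leq n_{k+1}\leq n$. Applying (\ref{split1}) with $m=n_k,\ldots,n_1$ gives
$$L_{n_1}\cdots L_{n_{k+1}}\lesssim\prod_{i=0}^k\widehat\lambda_{k+1-i}(n_{i+1}-n_i).$$
Set $\bar d_q:=\max_{j\leq q}d_j$ and $\bar d_{-1}:=0$. If at most $q$ of the $n_i$ exceed $1$, the factors with $k+1-i>q$ are bounded, so the product is $\lessapprox\bar d_q^{\,n}$. By (\ref{split2}), the same statement holds for $F\cdot L_{n_1}\cdots L_{n_k}$. The expansion of $M_q$ has polynomially many terms, and those containing $F$ twice vanish. Hence $M_q\lessapprox\bar d_q^{\,n}+G\bar d_{q-1}^{\,n}$. By log-concavity, $\bar d_{p-j}\leq d\mu^{-j}$ and $\bar d_{p+j}\leq d\nu^j$ for $j\geq0$. The lemma follows.
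\end{proof}

\subsection{Convergence of the pull-backs}

Assume (\ref{gap}) and define $T_n:=\lambda_p(n)^{-1}(f^n)^*(\omega^p)$, which has mass $1$. We consider three types of test forms $\Phi$:
\begin{enumerate}
\item[(i)] smooth $(k-p,k-p)$-forms on $X$ with $\|\Phi\|_{C^2}\leq1$;
\item[(ii)] forms $\varphi\,\omega^{k-p}$ with $\varphi$ smooth, $|\varphi|\leq2$ and $\ddc\varphi\geq-\omega$;
\item[(iii)] the form $f^*(\omega^{k-p})$.
\end{enumerate}

\begin{proposition}\label{prop_rank}
Let $1\leq G\leq\mu^n$, and let $D_1,\ldots,D_p$ be divisors over a finite extension $K'\subset\C$ of $K$, controlled by $B_{n,G}$. Let $\Theta$ be the product of their curvature forms on the principal component. Then, for $\Phi$ as above,
$$\Big|\int\Theta\wedge\Phi-\int\Theta\wedge\omega^{k-p}\int T_n\wedge\Phi\Big|\lessapprox d^n\Big(\frac{\nu^n+G}{\mu^n}\Big)^{1/2}.$$
The constants depend only on $X$, $f$, the constants of control and a bound for $[K':\Q]$.
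\end{proposition}
\begin{proof}
In a chart, the constant $(k-p,k-p)$-forms are spanned by products of forms $\ddc|l|^2$ with $l$ linear. So, using a partition of unity, a form of type (i) is a linear combination of a bounded number of forms $\varphi_0\,\ddc\varphi_1\wedge\ldots\wedge\ddc\varphi_{k-p}$, with bounded coefficients and with real functions $\varphi_i$ of bounded $C^2$ norm. For such a form, take $P:=[\varphi_0]\cdots[\varphi_{k-p}]$. For type (ii), take $P:=[\varphi]\cdot L^{k-p}$. For type (iii), take $P:=[1]\cdot L_1^{k-p}$.

Apply Proposition \ref{prop_det} with $q=p$ and
$$P':=F\cdot L^{k-p},\qquad Q:=D_1\cdots D_p,\qquad Q':=L_n^p.$$
By (\ref{test}), the determinant is $2\lambda_p(n)/[K':\Q]$ times the difference to be estimated. We conclude using Lemma \ref{lem_M} and $\lambda_p(n)\gtrsim d^n$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th_green}.}
We can assume that $\delta<1$. Proposition \ref{prop_rank}, with $G=1$ and $D_j=L_{n-1}$, gives
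\begin{equation}\label{cauchy}
\Big|\int(T_n-T_{n-1})\wedge\Phi\Big|\lesssim\delta^n
\end{equation}
for the three types of forms. Using type (i), we see that $T_n$ converges with speed $\delta^n$ to a positive closed current $T_\infty$ of mass $1$.

For type (iii), we have $\int T_n\wedge\Phi=d_k\lambda_p(n-1)/\lambda_p(n)$. So $\lambda_p(n-1)/\lambda_p(n)$ converges with speed $\delta^n$, and its limit is necessarily $1/d$. Hence $d^{-n}\lambda_p(n)=c+O(\delta^n)$ for some $c>0$. The estimate in the theorem holds with $T:=cT_\infty$.

For type (ii), summing (\ref{cauchy}) gives $|\langle T_n-T_\infty,\varphi\,\omega^{k-p}\rangle|\lesssim\delta^n$. An $\omega$-psh function is a decreasing limit of smooth ones \cite{BK}, so this bound holds for every $\omega$-psh function $\varphi$ with $-1\leq\varphi\leq0$. Let $u\leq0$ be $\omega$-psh, take $\varphi:=\max(u/j,-1)$, and let $j\to\infty$. Since $T_n$ has integrable coefficients, the mass of $T_\infty$ on $\{u=-\infty\}$ is $O(\delta^n)$ for every $n$. Hence $T$ has no mass on pluripolar sets.

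On $X\setminus Z$, the map $f$ is a local biholomorphism, so we can pass to the limit in $f^*(f^n)^*(\omega^p)=(f^{n+1})^*(\omega^p)$. This gives the invariance. \hfill$\square$

\subsection{Invariant currents without the gap}

\begin{proposition}\label{prop_nogap}
Let $f$ be defined over a number field, with $d_{p-1}<d_p$. Then $f$ admits an invariant positive closed $(p,p)$-current of mass $1$.
\end{proposition}
\begin{proof}
For $0<r<1/d$, consider the convergent series
$$S(r):=\sum_{n\geq0}r^n(f^n)^*(\omega^p),\qquad\sigma(r):=\|S(r)\|,\qquad\widehat\sigma(r):=\sum_{n\geq0}r^n\widehat\lambda_p(n).$$
Since $\lambda_p(n)\gtrsim d^n$, we have $\sigma(r)\to\infty$ as $r\to1/d$. Fix $m$ such that $2^k\lambda_{p-1}(m)\leq d^m/2$. By (\ref{split3}), we have $\widehat\sigma\leq C\sigma+\widehat\sigma/2$, so $\widehat\sigma\lesssim\sigma$. On the other hand, (\ref{induction}) gives
$$\int v\,(f^n)^*(\omega^p)\wedge\omega^{k-p}\lesssim E\cdot L^{k-p}\cdot L_n^p\lesssim\widehat\lambda_p(n).$$
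Therefore, if $T$ is a limit value of $S(r)/\sigma(r)$ as $r\to1/d$, the function $v$ is integrable for its trace measure. So $T$ has no mass on $Z$. Outside $Z$, we have $rf^*S(r)=S(r)-\omega^p$, which gives $f^*T=d_pT$.
\end{proof}

\section{Equidistribution of subvarieties}\label{s_equi}

We prove here Theorem \ref{th_equi}. We first replace $[H_n]$ by a product of curvature forms. This settles the case where $H$ is defined over a number field, with estimates which are uniform enough to reach every $H$ by approximation.

\subsection{Regularization of the preimages}

A {\it system} is a tuple $t=(s_1,\ldots,s_p,z)$ of homogeneous polynomials, none identically zero on $X$, such that the $s_j$ have the same degree and $s=(s_1,\ldots,s_p)$ vanishes transversally on $X\setminus\{z=0\}$. Let $H(t)$ be the closure of $\{s=0,\ z\neq0\}$ in $X$.

Every $H$ of pure codimension $p$ has this form. Indeed, general polynomials $s_j$ of large degree in the ideal of $H$ vanish transversally at a general point of each component of $H$. We then choose $z$ vanishing on the other components of $\{s=0\}$ and on the non-transversal locus, but on no component of $H$. If $H$ is defined over a number field, we can take $t$ with algebraic coefficients.

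Fix the degrees of the polynomials. From now on, the constants may depend on them. We identify $t$ with the list of its coefficients, and we denote by $V(t)$ its Zariski closure over $K$. Let $\nabla$ be the Fubini-Study connection on $X$.

\begin{lemma}\label{lem_normal}
There is an integer $\alpha$ such that every system $t$ satisfies, after multiplying its polynomials by positive rational numbers,
$$\|s_j\|,\|z\|\leq1/3\qquad\mbox{and}\qquad\max_j\|s_j\|+\|\nabla s_1\wedge\ldots\wedge\nabla s_p\|\geq\|z\|^\alpha\quad\mbox{on }X.$$
The points of $V(t)$ close to $t$ are systems, and one choice of multipliers works for all of them.
\end{lemma}
\begin{proof}
The systems form a constructible set defined over $K$, hence a finite union of affine varieties $V_i$. Cover $X$ by finitely many affine charts $U$. By the Nullstellensatz on $V_i\times U$, a fixed power $z^\alpha$ lies in the ideal generated by the $s_j$ and by the minors of order $p$ of their Jacobian matrix. This gives the last inequality up to a factor which is locally bounded on $V_i$. We rescale the $s_j$, and then $z$ in order to absorb this factor. Finally, a $V_i$ containing $t$ contains a neighbourhood of $t$ in $V(t)$.
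\end{proof}

We call such a system {\it normalized}. For a normalized system and $H=H(t)$, define
$$w_n:=\sum_{i<n}v\circ f^i-\log\|z\|\circ f^n\ \geq n+1.$$
This is a smooth exhaustion function on the Zariski open set $X_n$ of points $x$ such that $x,\ldots,f^{n-1}(x)\notin Z$ and $z(f^n(x))\neq0$. The set $H_n\cap X_n$ is dense in $H_n$, and it is cut out transversally by $s\circ f^n$.

By \L ojasiewicz's inequality, $(Df)^{-1}$ and the derivatives of order $\leq3$ of $f$ and $v$, in fixed charts, are bounded by $e^{Cv}$. The chain rule gives, on $X_n$, for $1\leq l\leq3$ and $0\leq i\leq n$,
\begin{equation}\label{deriv}
\|D^lf^i\|+\|D^l(w_{n-i}\circ f^i)\|+\|(Df^n)^{-1}\|\leq e^{Cw_n}.
\end{equation}
Moreover, $f^n$ is at most $d_k^n$-to-one on $X_n$.

Let $a$ be a positive integer and set $g_j:=-\log\|s_j\|\circ f^n-aw_n$. The form $\ddc\chi(g_j)$, defined where $g_j$ is finite, extends to a smooth closed form $\theta_j$ on $X_n$. The product
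$$\Theta_n:=\theta_1\wedge\ldots\wedge\theta_p$$
is supported in a tube around $H_n$ which becomes very thin near $X\setminus X_n$.

\begin{lemma}\label{lem_tube}
For every $\beta>0$, there are $a$ and $C$, independent of $n$ and of the normalized system, with the following property. Let $\Phi$ be a smooth form on a modification of $X$ whose coefficients on $X_n$, and their derivatives of order $\leq2$, are bounded by $e^{\beta w_n}$. If $\Theta_n\wedge\Phi$ is integrable, then
$$\Big|\int_{X_n}\Theta_n\wedge\Phi-\int_{H_n\cap X_n}\Phi\Big|\leq C.$$
\end{lemma}
\begin{proof}
For $\tau\geq0$, define $\theta_{j,\tau}$ and $\Theta_{n,\tau}$ using $g_j-\tau$ instead of $g_j$. The functions $\chi(g_j-\tau)-g_j$ are smooth and locally uniformly quasi-psh on $X_n$, and they decrease to $-g_j$ as $\tau\to\infty$. Since $s\circ f^n$ vanishes transversally, the continuity of wedge-products along decreasing sequences \cite[Chapter III]{Demailly} gives $\Theta_{n,\tau}\to[H_n]$ near $H_n\cap X_n$. Elsewhere in $X_n$, the form $\Theta_{n,\tau}$ vanishes locally for large $\tau$. Moreover,
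$$-\frac{\partial\Theta_{n,\tau}}{\partial\tau}=\ddc U_\tau,\qquad U_\tau:=\sum_j\chi'(g_j-\tau)\bigwedge_{i\neq j}\theta_{i,\tau}.$$

We estimate $U_\tau$ on the layer $\{m\leq w_n<m+1\}$, where $m>n$ is an integer. Set $r:=e^{-\tau-am}$. The constants $C$ in the exponents below do not depend on $a$. Where $\chi''(g_j-\tau)\neq0$, we have $\|s_j\|\circ f^n\geq e^{-1-a}r$. So (\ref{deriv}) gives $\|\theta_{j,\tau}\|\leq C_ae^{Cm}r^{-2}$, and hence
$$\|U_\tau\|\leq C_ae^{Cm}r^{2-2p}.$$
The support of $U_\tau$ in the layer is sent by $f^n$ into
$$\big\{\max_j\|s_j\|\leq3r,\ \ \|z\|\geq e^{-m-1}\big\}.$$
This set has volume at most $e^{Cm}r^{2p}$. Indeed, this is clear unless $r$ is much smaller than $e^{-\alpha m}$. In that case, by Lemma \ref{lem_normal}, the map $s$ has Jacobian $\gtrsim e^{-\alpha m}$ on the set, in bounded affine charts. Its fibers have bounded volume by B\'ezout's theorem, and the co-area formula gives the bound. By (\ref{deriv}), the support of $U_\tau$ in the layer also has volume at most $e^{Cm}r^{2p}$.

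Therefore, the mass of $U_\tau$ on the layer is at most $C_ae^{(C-2a)m-2\tau}$. For $a$ large, $U:=\int_0^\infty U_\tau\,d\tau$ satisfies
$$\int_{X_n}e^{aw_n}\|U\|\,\omega^k\leq C_a\qquad\mbox{and}\qquad\ddc U=\Theta_n-[H_n]\quad\mbox{on }X_n.$$
Test this identity on the compactly supported form $\rho(w_n-m)\Phi$. Its $\ddc$ is bounded by $e^{aw_n}$ if $a$ is large enough. Letting $m\to\infty$ gives the result.
\end{proof}

We also need to bound the components of $H_n$ which are lost at the next step.

\begin{lemma}\label{lem_loss}
Let $Z'$ be a fixed hypersurface section of $X$. The mass of $[H_n]$ on $Z'$ is $\lesssim\lambda_{p-1}(n)$.
\end{lemma}
\begin{proof}
Let $Y$ be the closure of the common zero set in $X_n$ of $p-1$ general linear combinations of the $s_j\circ f^n$. It contains $H_n$, and it is smooth of codimension $p-1$ along $H_n\cap X_n$. By Bertini's theorem, it has pure codimension $p-1$ and no component in $Z'$. B\'ezout's inequality, on a modification where $f^n$ is holomorphic, gives $\deg Y\lesssim\lambda_{p-1}(n)$. The components of $H_n$ contained in $Z'$ are components of $Y\cap Z'$, and the lemma follows.
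\end{proof}

\subsection{Subvarieties defined over a number field}

Let $t$ be a normalized system with coefficients in a number field $K'$, with $K\subset K'\subset\C$. Assume that its logarithmic Weil height, as a point of an affine space, is at most $c_0G$, where $G\geq1$.

We associate to $s_j$ an effective arithmetic divisor $S_j$ as follows. Add to the divisor of $s_j$ the fibers given by the denominator ideal of $t$. On the component of an embedding $\sigma$, add to $-\log\|s_j^\sigma\|$ the constant $\log^+(3\sup\|s_j^\sigma\|)$. This constant is zero on the principal component. The correction comes from ${\rm Spec}\,O_{K'}$ and has degree $O(G)$, so $C(L+GF)-S_j$ is nef. Define $S_0$ in the same way from $z$, and set
$$W_n:=\sum_{i<n}(f^i)^*E+(f^n)^*S_0,\qquad D_j:=\big((f^n)^*S_j-aW_n\big)^+\quad(1\leq j\leq p).$$
The divisors $W_n$ and $(f^n)^*S_j$ are effective and controlled by $B_{n,G}$. By Lemma \ref{lem_plus}, the $D_j$ are controlled by $B_{n,G}$. On the principal component, the Green function of $W_n$ is $w_n$ and the curvature of $D_j$ is $\theta_j$. In particular, $\Theta_n$ is smooth on a modification of $X$.

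Fix an integer $l\geq1$ and $0<\epsilon\leq1$ with $\epsilon G\geq1$. For $n\geq l$, let $\psi_n$ denote either the constant $1$ or the cut-off function
\begin{equation}\label{psi}
\psi_n:=(\epsilon G)^{-1}\chi\big(\epsilon G-w_l\circ f^{n-l}\big).
\end{equation}
In both cases, $0\leq\psi_n\leq1$ and $\psi_{n+1}=\psi_n\circ f$. Define
$$m_n:=\lambda_p(n)^{-1}\int_{H_n}\psi_n\,\omega^{k-p}.$$
By (\ref{deriv}), we can fix $\beta$ and $a$ once and for all so that Lemma \ref{lem_tube} applies to the forms of type (i), to $\psi_n\omega^{k-p}$ and to $\psi_nf^*(\omega^{k-p})$.

\begin{proposition}\label{prop_alg}
{\rm(a)} If $G\leq\mu^n$ and $\|\Phi\|_{C^2}\leq1$, then
$$\big|\big\langle[H_n]-\|H_n\|\,T_\infty,\Phi\big\rangle\big|\lessapprox d^n\Big(\frac{\nu^n+G}{\mu^n}\Big)^{1/2}.$$
{\rm(b)} If $G\geq\nu^n$ and $n>l$, then
$$|m_n-m_{n-1}|\lessapprox\Big(\frac{\nu^n}G+\frac{\nu^n}{\mu^n}\Big)^{1/2}.$$
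The constants depend only on $X$, $f$, the degrees of the system, $c_0$, $\epsilon$ and a bound for $[K':\Q]$. In {\rm(b)} with $\psi_n=1$, they do not depend on the last two.
\end{proposition}
\begin{proof}
Assertion (a) follows from Proposition \ref{prop_rank}, Lemma \ref{lem_tube}, the speed of convergence of $T_n$, and B\'ezout's bound $\|H_n\|\lesssim\lambda_p(n)$.

For (b), let $\eta$ denote the right hand side and set
$$I:=\int_{H_n}\psi_n\,\omega^{k-p},\qquad I':=\int_{H_n}\psi_n\,f^*(\omega^{k-p}).$$
We first show that
\begin{equation}\label{shift}
\Big|\frac I{\lambda_p(n)}-\frac{I'}{d_k\lambda_p(n-1)}\Big|\lessapprox\eta.
\end{equation}
For $p=k$ the left hand side vanishes, so assume that $p<k$. If $\psi_n=1$, let $D_0:=GF$ and $\kappa:=1$. Otherwise, let
$$D_0:=\big([\epsilon G]-(f^{n-l})^*W_l\big)^+\qquad\mbox{and}\qquad\kappa:=2\epsilon/[K':\Q].$$
Since the Green function of $W_l$ is at least $1$ on every component, we have $D_0=[\epsilon G\psi_n]$ in this case. By Lemma \ref{lem_plus}, $D_0$ is controlled by $B_{n,G}$. We apply Proposition \ref{prop_det}, now with $q=p+1$, to
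$$P:=L^{k-p},\qquad P':=L_1^{k-p},\qquad Q:=D_0\cdot D_1\cdots D_p,\qquad Q':=GF\cdot L_n^p.$$
By (\ref{test}) and Lemma \ref{lem_tube},
\begin{align*}
P\cdot Q&=\kappa G\,(I+O(1)), & P\cdot Q'&=G\lambda_p(n),\\
P'\cdot Q&=\kappa G\,(I'+O(1)), & P'\cdot Q'&=Gd_k\lambda_p(n-1).
\end{align*}
Since $G\geq\nu^n$, Lemma \ref{lem_M} gives $M_{p+1}\sqrt{M_pM_{p+2}}\lessapprox G^2d^{2n}\eta$. This proves (\ref{shift}), because $d^{-n}\leq\mu^{-n}\leq\eta$.

Each point of $X$ has at most $d_k$ preimages in $X\setminus Z$, and exactly $d_k$ if it is outside some hypersurface section $Z'$. By a change of variables and Lemma \ref{lem_loss},
$$0\leq d_k\lambda_p(n-1)\,m_{n-1}-I'\lesssim\lambda_{p-1}(n-1)\lessapprox d^n\mu^{-n}.$$
Together with (\ref{shift}), this gives (b).
\end{proof}

For a fixed $n$ and an arbitrary system $t$, the sets $H_n\cap X_n$ attached to the systems in $V(t)$ form an algebraic family defined over $K$. By generic flatness, {\it the degree $\|H_n\|$ is constant on a Zariski open subset of $V(t)$ which contains $t$}. This allows us to remove the arithmetic hypothesis from the estimate of degrees.

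\begin{corollary}\label{cor_mass}
Let $\sqrt{\nu/\mu}<\delta<1$. For every system $t$ with complex coefficients and $H=H(t)$, there is a number $c(H)\geq0$ such that
$$\big|\lambda_p(n)^{-1}\|H_n\|-c(H)\big|\leq C\delta^n.$$
The constant $C$ depends on $t$ only through the degrees of its polynomials.
\end{corollary}
\begin{proof}
It is enough to bound the difference between two consecutive terms. By the above observation, we can assume for this purpose that $t$ has algebraic coefficients. Normalize $t$ and apply Proposition \ref{prop_alg}(b) with $\psi_n=1$, $c_0=1$ and $G\to\infty$.
\end{proof}

If $H$ is defined over a number field, Corollary \ref{cor_mass} and Proposition \ref{prop_alg}(a) with $G=1$ give the convergence in Theorem \ref{th_equi}, with the stated speed.

The last assertion of that theorem also follows. Fix $n$ such that $C\delta^n\leq\epsilon$, where $C$ is the constant for systems of linear forms. By Bertini's theorem, on a modification where $f^n$ is holomorphic, we have $\|H_n\|=\lambda_p(n)$ for $H=X\cap P$ with $P$ in a Zariski dense open set. For these $P$, we get $c(H)\geq1-\epsilon$.

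\subsection{Arbitrary subvarieties}

Let $H=H(t)$ be arbitrary. By Lemma \ref{lem_normal}, we can assume that all points of $V(t)$ close to $t$ are normalized. For $n$ large, set
$$G:=(\mu\nu)^{n/2}.$$
There is a point $t'\in V(t)$, depending on $n$, such that $|t'-t|\leq e^{-G}$, which is defined over a number field of bounded degree and has height $O(G)$. Indeed, choose a transcendence basis among the coefficients of $t$. It gives local coordinates on $V(t)$ at $t$. Approximate these coordinates by elements of $\Q(\sqrt{-1})$ with denominators of order $e^G$. The other coefficients satisfy fixed polynomial equations over these coordinates, which gives the bounds on degree and height.

We denote by $H'$, $H'_m$ and $w'_m$ the objects associated with $t'$. For $m$ fixed and $n$ large, we have $\|H'_m\|=\|H_m\|$. So Corollary \ref{cor_mass} and Proposition \ref{prop_alg}(a) give
\begin{equation}\label{approx}
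\|H'_n\|=\|H_n\|+o(d^n)\qquad\mbox{and}\qquad d^{-n}[H'_n]\to c(H)T.
\end{equation}
We can compare $H_n$ and $H_n'$ only where $w'_n$ is small with respect to $G$. The following lemma shows that this is enough.

\begin{lemma}\label{lem_deep}
For every $0<\epsilon\leq1$, the mass of $[H'_n]$ on $\{w'_n\geq3\epsilon G\}$ is $o(d^n)$.
\end{lemma}
\begin{proof}
Fix $l\geq1$ and write $w'_n=\sum_{i<n-l}v\circ f^i+w'_l\circ f^{n-l}$. We treat the two parts separately.

For $i<n$, no component of $H_n'$ lies in the support of $(f^i)^*E$. So (\ref{induction}) and Lemma \ref{lem_bezout}, applied to the divisors $(f^n)^*S_j$, give
$$\int_{H'_n}(v\circ f^i)\,\omega^{k-p}\lesssim L^{k-p}\cdot L_i\cdot H'_n\lesssim L^{k-p}\cdot L_i\cdot(L_n+GF)^p.$$
By Lemma \ref{lem_M}, the term without $F$ is $\lessapprox d^n\nu^n$, so its sum over $i$ is $o(Gd^n)$. By (\ref{split2}), the term with $F$ is $\lesssim G\lambda_p(i)\lambda_{p-1}(n-i)$. We know that $\lambda_p(i)\lesssim d^i$. Hence the mass of $d^{-n}[H_n']$ on the set where the first part exceeds $\epsilon G$ is at most
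\begin{equation}\label{first}
C\epsilon^{-1}\sum_{j>l}d^{-j}\lambda_{p-1}(j)+o(1),
\end{equation}
with $C$ independent of $l$.

For the second part, let $\psi_m$ be given by (\ref{psi}) for the system $t'$, and define
$$b_m:=\lambda_p(m)^{-1}\int_{H'_m}(1-\psi_m)\,\omega^{k-p}\qquad\mbox{for } l\leq m\leq n.$$
For $m$ fixed, $b_m\to0$ as $n\to\infty$. Indeed, on compact subsets of $X_m$, the function $\psi_m$ tends uniformly to $1$, and $[H'_m]$ tends to $[H_m]$ by the implicit function theorem. No mass escapes from $X_m$, because $\|H'_m\|=\|H_m\|$.

On the other hand, $G\geq(\mu\nu)^{m/2}$ for $m\leq n$. So the two cases of Proposition \ref{prop_alg}(b) give
$$|b_m-b_{m-1}|\leq C(\nu/\mu)^{m/5}\qquad\mbox{for }l<m\leq n,$$
with $C$ independent of $m$ and $n$. It follows that $b_n\to0$. Since $\psi_n$ vanishes where $w'_l\circ f^{n-l}\geq2\epsilon G$, the mass of $[H'_n]$ on that set is $o(d^n)$. We conclude by letting $l\to\infty$ in (\ref{first}).
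\end{proof}

\noindent{\bf End of the proof of Theorem \ref{th_equi}.}
Over a Zariski open subset of $V(t)$ containing $t$, a resolution of the total space of the family $H(\cdot)$ is a proper submersion, and its fibers map birationally onto the varieties of the family. By Ehresmann's theorem, we have
$$|\langle[H]-[H'],\Psi\rangle|\lesssim|t-t'|\,\|\Psi\|_{C^1}$$
for every smooth form $\Psi$ on $X$.

Let $\Phi$ be a smooth test form and let $\rho_n:=\rho(w'_n-3\epsilon G)$. The map $f^n$ is a local biholomorphism, at most $d_k^n$-to-one, near the compact support of $\rho_n$. So $\Psi:=(f^n)_*(\rho_n\Phi)$ is a smooth form on $X$. By (\ref{deriv}), we have $\|\Psi\|_{C^1}\leq e^{C\epsilon G}$ for $n$ large, with $C$ independent of $\epsilon$. Fix $\epsilon<1/C$. Then
$$\big|\langle[H_n]-[H'_n],\rho_n\Phi\rangle\big|=\big|\langle[H]-[H'],\Psi\rangle\big|\lesssim e^{(C\epsilon-1)G}\to0.$$
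By Lemma \ref{lem_deep}, the current $(1-\rho_n)[H'_n]$ has mass $o(d^n)$. Taking $\Phi=\omega^{k-p}$ and using the first part of (\ref{approx}), we see that $(1-\rho_n)[H_n]$ also has mass $o(d^n)$. Hence $d^{-n}([H_n]-[H'_n])\to0$. The second part of (\ref{approx}) completes the proof. \hfill$\square$

\section{Maps with transcendental coefficients}\label{s_trans}

In this paragraph, we prove Theorems \ref{th_family} and \ref{th_example}. We use the product formula of Dinh and Nguy\^en \cite{DN}: if a map preserves a fibration, its dynamical degree of order $q$ is the maximum, over $i+j=q$, of the product of the degree of order $i$ on the base by the relative degree of order $j$.

\subsection{Almost every member of a family}

\noindent{\bf Proof of Theorem \ref{th_family}.}
Let $k$ be the dimension of the fibers and $d_q$ the dynamical degrees of a very general $f_t$. The product formula gives
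$$d_{p-1}(\widehat f)=d_{p-1},\qquad d_p(\widehat f)=d_p,\qquad d_{p+1}(\widehat f)\leq\max(d_p,d_{p+1}).$$
So $\widehat f$ satisfies (\ref{gap}). By Theorem \ref{th_green}, the currents $R_n:=d^{-n}(\widehat f^{\,n})^*(\omega^p)$ converge on $Y$ to a current $R$, with speed $\delta^n$ for some $\delta<1$.

Let $\Phi$ be a smooth $(k-p,k-p)$-form on $Y$, and consider the integrable function $h_n:=\pi_*((R_{n+1}-R_n)\wedge\Phi)$ on $V$. We have $|\int h_n\xi|\lesssim\delta^n\|\xi\|_{C^2}$ for smooth functions $\xi$. Moreover, $\ddc h_n=\pi_*((R_{n+1}-R_n)\wedge\ddc\Phi)$ has bounded mass. If $P_\tau$ denotes the heat semigroup of a K\"ahler metric on $V$, we deduce for $0<\tau\leq1$ that
$$\|h_n\|_{L^1}\leq\|h_n-P_\tau h_n\|_{L^1}+\|P_\tau h_n\|_{L^1}\lesssim\tau+\delta^n/\tau.$$
With $\tau=\delta^{n/2}$, this shows that $\sum|h_n|$ is finite almost everywhere.

Apply this to a countable dense family of forms containing $\omega^{k-p}$. For almost every $t$, the currents $d^{-n}(f_t^n)^*(\omega^p)$ converge to a current $T_t$. It is non-zero since $\lambda_p(n)\gtrsim d^n$, and $f_t^*T_t=d_pT_t$ where $f_t$ is a local biholomorphism. Finally, if $\Omega$ is a volume form on $V$, the measure $R\wedge\omega^{k-p}\wedge\pi^*\Omega$ is the integral of the trace measures of the $T_t$. It has no mass on the indeterminacy and critical sets of $\widehat f$. Hence $T_t$ is invariant for almost every $t$. \hfill$\square$

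\subsection{Maps without Green current}

Let $t=(a,b)$ with $|a|=|b|=1$. Denote by $f_t$ the map in Theorem \ref{th_example} and by $g_t$ its first component. We have $g_t={\rm diag}(a,b,1)\circ g_{(1,1)}$, and $g_{(1,1)}$ is a quadratic involution of $\P^2$. The indeterminacy sets of $g_t$ and $g_t^{-1}$ are
$$I^+=\{[0:1:1],[1:0:1],[1:1:0]\},\qquad I^-=\{[0:b:1],[a:0:1],[a:b:0]\}.$$
The curves contracted by $g_t$ are three lines, which are sent to the points of $I^-$.

The sides $\{x=0\}$, $\{y=0\}$ and $\{z=0\}$ of the coordinate triangle are invariant. In the coordinates $y/z$, $x/z$ and $x/y$, the map acts on them as the rotations with multipliers $\tau=-b$, $-a$ and $-a/b$. On each side, $I^+$ is the point $1$ and $I^-$ is the point $-\tau$. We call a side {\it resonant} if the orbit of the second point reaches the first one, that is, if $\tau^m=-1$ for some $m\geq1$.

By the usual criterion for algebraic stability \cite{Sibony}, $\deg g_t^n=2^n$ for all $n$ if and only if no side is resonant. Otherwise, $\deg g_t^n=o(2^n)$ by sub-multiplicativity. Let $\mathcal N$ be the set of parameters without resonant side. It is residual in the torus. For $t\in\mathcal N$, the product formula gives $(d_1,d_2,d_3)=(2,4,2)$.

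We use the Segre embedding, so $\omega=\omega_1+\omega_2$ is the sum of the Fubini-Study forms of the two factors. For $t\in\mathcal N$, consider the probability measures
$$\sigma_{n,t}:=\tfrac12\,4^{-n}(f_t^n)^*(\omega^2)\wedge\omega_1=4^{-n}(f_t^n)^*(\omega_1\wedge\omega_2)\wedge\omega_1.$$

\begin{lemma}\label{lem_escape}
Let $n\geq1$ and assume that $\{x=0\}$ is the only resonant side for $t_0$. Then
$$\limsup_{t\to t_0,\ t\in\mathcal N}\sigma_{n,t}\{|w|\leq2\}\leq2^{-n}\deg g_{t_0}^n.$$
If $\{y=0\}$ is the only resonant side, the same estimate holds for $\{|w|\geq1/2\}$.
\end{lemma}
\begin{proof}
Let $\Lambda,\Lambda'$ be lines in $\P^2$ and let $c\in\C^*$. For $t\in\mathcal N$ and general lines, there are exactly $2^n$ orbits $\xi_j=[x_j:y_j:z_j]$, $0\leq j\leq n$, of $g_t$ which avoid the triangle and satisfy $\xi_0\in\Lambda$ and $\xi_n\in\Lambda'$. By Crofton's formula, $\sigma_{n,t}$ is the average, over $(\Lambda,\Lambda',c)$, of the equidistributed measure on the $4^n$ points $(\xi_0,w)$ such that
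\begin{equation}\label{fiber}
w^{2^n}\prod_{j<n}(x_j/y_j)^{2^{n-1-j}}=c.
\end{equation}

Take a sequence of parameters in $\mathcal N$ tending to $t_0$, and lines which are general for $t_0$ and for all these parameters. After extracting a subsequence, each of the $2^n$ orbits converges to a chain $(\xi_0,\ldots,\xi_n)$ whose consecutive pairs lie in the closure of the graph of $g_{t_0}$.

Such a chain does not meet a non-resonant side. Otherwise, we could follow it backward on that side until time $0$ or until $I^-$, and forward until time $n$ or until $I^+$. An iterate of the rotation would then send a point of $\Lambda\cup I^-$ to a point of $\Lambda'\cup I^+$. This is impossible for general lines.

A chain which avoids the whole triangle is a true orbit of $g_{t_0}$. There are at most $\deg g_{t_0}^n$ of them. They correspond to transverse intersections, so each is the limit of only one orbit.

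Every other chain meets $\{x=0\}$ and avoids $\{y=0\}$. It meets $\{x=0\}$ at some time $j<n$, because $\Lambda'\cap I^-=\varnothing$. For the corresponding orbits, the product in (\ref{fiber}) tends to $0$, so $|w|\to\infty$. Fatou's lemma gives the first estimate. The second one is obtained in the same way.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{th_example}.}
The parameters for which $\{x=0\}$ is the only resonant side are dense in the torus: take $(-b)^m=-1$ for some $m$, and $a$ not a root of unity. Fix $n_0$. By Lemma \ref{lem_escape}, there is a dense open subset of the torus in which every $t\in\mathcal N$ satisfies $\sigma_{n,t}\{|w|\leq2\}<1/3$ for some $n\geq n_0$. The same holds for $\{|w|\geq1/2\}$.

By Baire's theorem, for $t$ in a residual set, each of these two inequalities holds for infinitely many $n$. Let $0\leq\varphi\leq1$ be a smooth function of $w$, equal to $0$ for $|w|\leq1/2$ and to $1$ for $|w|\geq2$. Its integral for $\sigma_{n,t}$ is infinitely often larger than $2/3$ and infinitely often smaller than $1/3$. Therefore, $4^{-n}(f_t^n)^*(\omega^2)$ does not converge. \hfill$\square$

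\end{document}
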